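\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,hyperref}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\ord}{ord}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Dense orbits of algebraic points]{Dense orbits of algebraic points under multiplicative semigroups of $\N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
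Let $\Sigma$ be a multiplicative semigroup of positive integers with three multiplicatively independent elements. We prove that if $1,\alpha_1,\dots,\alpha_d$ are real algebraic numbers, linearly independent over $\Q$, then $\{(s\alpha_1,\dots,s\alpha_d)\colon s\in\Sigma\}$ is dense in $\T^d$. The dimension is arbitrary, although for transcendental points the conclusion is known to fail when $d$ is large. More generally, a long piece of any orbit is almost dense, unless some bounded integer combination of the coordinates is very well approximated by a rational number with smooth denominator. We also obtain joint density along $\Sigma$ for polynomials with algebraic coefficients.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Orbits in higher dimensions}
Positive integers $a_1,\dots,a_r$ are \emph{multiplicatively independent} if $a_1^{n_1}\cdots a_r^{n_r}\neq1$ for all non-zero $(n_1,\dots,n_r)\in\Z^r$. Furstenberg~\cite{F} proved that if a multiplicative semigroup $\Sigma\subset\N$ has two multiplicatively independent elements, then $\Sigma x$ is dense in $\T=\R/\Z$ for every irrational $x$. We study the simultaneous version of this statement. Call $x\in\T^d$ \emph{totally irrational} if $1,x_1,\dots,x_d$ are linearly independent over $\Q$. For which such points is the orbit $\Sigma x$ dense in $\T^d$?

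Every subtorus is $\Sigma$-invariant, so Berend's theorem on irreducible actions~\cite{Be1} does not apply. It is known that minimal sets are finite~\cite{Be2} and that closed invariant sets have integer Hausdorff dimension~\cite{MP}. Yu~\cite{Y} showed that every totally irrational point of $\T^2$ has a dense orbit under $2,3,5$, and Lindenstrauss and Wang~\cite{LW} proved a related result for pairs of points under Cartan actions of rank at least three. In high dimensions the picture changes. Maucourant~\cite[Theorem~2]{M} constructed totally irrational points with non-dense orbits for $r$ generators and $d\geq2r$, for instance in $\T^6$ for the generators $2,3,5$.

Thus, for a fixed finitely generated semigroup, a theorem valid in all dimensions must involve a Diophantine hypothesis. Irregular orbits also occur for the diagonal group in the space of lattices. There, Lindenstrauss conjectured that a matrix with algebraic entries that lies in no proper rational parabolic subgroup has a homogeneous orbit closure (see the discussion of Conjecture~6 in~\cite{L}). The counterpart on tori asks whether totally irrational algebraic points have dense orbits. We know of no earlier result that answers this in all dimensions for any one finitely generated semigroup.

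\subsection{Algebraic points}
We answer the question for every semigroup of rank at least three. For the rest of the paper, $a_1,a_2,a_3$ are multiplicatively independent elements of $\Sigma$, and $\cP$ is the set of primes dividing $a_1a_2a_3$. A positive integer is \emph{smooth} if all its prime factors lie in $\cP$.

\begin{theorem}\label{T:algebraic}
Let $\Sigma\subset\N$ be a semigroup with three multiplicatively independent elements, and let $d\in\N$. If $\alpha_1,\dots,\alpha_d$ are real algebraic numbers and $1,\alpha_1,\dots,\alpha_d$ are linearly independent over $\Q$, then the set
$$
\{(s\alpha_1,\dots,s\alpha_d)\colon s\in\Sigma\}
$$
is dense in $\T^d$.
\end{theorem}

For example, if $\theta$ is a real algebraic number of degree greater than $d$, then the multiples of $(\theta,\theta^2,\dots,\theta^d)$ by the integers $2^i3^j5^k$ are dense in $\T^d$. The next result applies to all points, and identifies the only possible obstruction to density.

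\begin{theorem}\label{T:dichotomy}
Let $\Sigma$ be as above, $d\in\N$, and $\ve>0$. There exist $c,J,N_0>0$ such that for every $x\in\T^d$ and $N\geq N_0$, at least one of the following holds:
\begin{enumerate}
\item the set $\{sx\colon s\in\Sigma,\ s\leq N\}$ is $\ve$-dense in $\T^d$;
\item $\norm{g\,\xi\cdot x}\leq N^{-c}$ for some smooth $g\leq N$ and some $\xi\in\Z^d$ with $0<|\xi|\leq J$.
\end{enumerate}
\end{theorem}

In particular, a point with non-dense orbit satisfies (2) for \emph{every} large $N$, with $\xi$ in a fixed finite set. By the examples in~\cite{M}, this can happen for totally irrational points. For algebraic ones it is ruled out by the following result~\cite{R}.

\begin{theorem*}[Ridout]
If $\alpha$ is a real algebraic irrational and $\ve>0$, then $\norm{g\alpha}\geq g^{-\ve}$ for all but finitely many smooth $g$.
\end{theorem*}

\subsection{Polynomials and tame points}
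A single real polynomial with an irrational non-constant coefficient takes a dense set of values modulo one along $\Sigma$, and two generators are enough for this~\cite{Kra,FHK}. As noted in~\cite{FHK}, the version for several polynomials is false. We show that it becomes true when the coefficients are algebraic.

\begin{theorem}\label{T:polynomial}
Let $\Sigma$ be as above and let $P_1,\dots,P_d$ be polynomials with real algebraic coefficients. Suppose that each non-trivial integer combination of them has an irrational non-constant coefficient. Then $\{(P_1(s),\dots,P_d(s))\colon s\in\Sigma\}$ is dense in $\T^d$.
\end{theorem}

To treat polynomials we use the device from~\cite{FHK} of acting by different powers of $s$ on different coordinates, with a distance adapted to these powers. Fix \emph{weights} $\ell_1,\dots,\ell_d\in\N$ and write
$$
t\circ x:=(t^{\ell_1}x_1,\dots,t^{\ell_d}x_d),
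$$
either for $t\in\N$ and $x\in\T^d$, or for $t>0$ and $x\in\R^d$. A non-zero $\xi\in\Z^d$ is \emph{homogeneous} if it is supported on coordinates of a single weight, denoted $\ell(\xi)$. Then $\xi\cdot(s\circ x)=s^{\ell(\xi)}\xi\cdot x$.

\begin{definition}
A point $x\in\T^d$ is \emph{tame} if for every homogeneous $\xi$ and every $\ve>0$ we have $\norm{g\,\xi\cdot x}\geq g^{-\ve}$ for all but finitely many smooth $g$.
\end{definition}

The coordinates of a tame point are irrational. The three theorems above are deduced from the following one.

\begin{theorem}\label{T:tame}
Let $\Sigma$ be as above and let $x\in\T^d$ be tame. Then $\{s\circ x\colon s\in\Sigma\}$ is dense in $\T^d$.
\end{theorem}

The proof is an induction on $d$. We show that the orbit closure contains a coset of a subtorus through a tame point, and then pass to the quotient. The difficulty is that tameness is easily lost in a limit. In Section~\ref{S:tame} we show that it can be kept when the multiplier $s$ is prescribed up to a bounded factor. This rests on a counting estimate, derived from the Subspace Theorem in Section~\ref{S:count}. Section~\ref{S:density} then adapts two known ideas: a set with many differences has positive dimension, as in~\cite{BLMV}, and most dilates of a large finite set are well distributed, as in~\cite{AP}.

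Our results have two limitations. The constants in Theorem~\ref{T:dichotomy} are ineffective, and we do not know whether two generators suffice. We use the third generator to make the multipliers of a given size into a two dimensional family.

\subsection{Notation}
From now on we assume, as we may, that $\Sigma$ is generated by $a_1,a_2,a_3$, and we include $1$ in $\Sigma$. We put $\ell:=\max_k\ell_k$ and $e(t):=e^{2\pi it}$. We write $\norm{t}$ for the distance from $t$ to $\Z$, and $|\xi|$ for the maximum norm on $\Z^d$. A set is \emph{$\eta$-separated} if its points are at mutual distance at least $\eta$. Implied constants may depend on $a_1,a_2,a_3$, $d$ and the weights.

For $w\in\T$ and $R>0$, let
$$
h(w,R):=\max\{-\log\norm{gw}\colon g\text{ smooth},\ g\leq e^R\}.
$$
This is non-decreasing in $R$, the condition $h(w,R)\leq C$ is closed in $w$, and
\begin{equation}\label{E:shift}
h(gw,R)\leq h(w,R+\log g)\quad\text{for smooth }g.
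\end{equation}
A point $x$ is tame if and only if $h(\xi\cdot x,R)=o(R)$ as $R\to\infty$, for each homogeneous $\xi$.

\section{Counting rational approximations}\label{S:count}
Let $S:=\cP\cup\{\infty\}$ and let $\Z_S$ be the ring of rationals with smooth denominator. We need the following form of the Subspace Theorem (see~\cite{Sch} or~\cite[Section~7.2]{BG}).

\begin{theorem*}[Schmidt, Schlickewei]
Let $k\geq2$ and $\ve>0$. For each $v\in S$, let $L_{v,1},\dots,L_{v,k}$ be linearly independent rational linear forms in $k$ variables. Put $H(\bx):=\prod_{v\in S}\max_j|\bx_j|_v$. Then the non-zero $\bx\in\Z_S^k$ with
$$
\prod_{v\in S}\prod_{j=1}^k|L_{v,j}(\bx)|_v\leq H(\bx)^{-\ve}
$$
lie in finitely many proper subspaces of $\Q^k$.
\end{theorem*}

For smooth $g$, let $\bb(g):=(\ord_p(g)\log p)_{p\in\cP}\in\R^\cP$. We give $\R^\cP$ the $\ell^1$ norm, so that $|\bb(g)|=\log g$. For $w\in\R$ and $y\in\Z_S$ with denominator $\den(y)$, let
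$$
\Delta_w(y):=-\log\bigl(\den(y)\,|w-y|\bigr).
$$

\begin{proposition}\label{P:count}
Let $\Pi_0$ be a two dimensional subspace of $\R^\cP$, let $A\geq1$, and put $c:=1/(|S|+1)$. There exists $C=C(\cP,\Pi_0,A)$ with the following property. Let $M\geq1$, let $L$ be sufficiently large in terms of $\cP,\Pi_0,A,M$, let $w\in\R$, and let $\Pi$ be a translate of $\Pi_0$. Then there are at most $CM^{2-c}$ numbers $y\in\Z_S$ such that
$$
\Delta_w(y)\geq L,\qquad\log\den(y)\leq ML,\qquad\operatorname{dist}\bigl(\bb(\den(y)),\Pi\bigr)\leq AL.
$$
\end{proposition}

\begin{remark}
The trivial bound is $O(M^2)$, and any power saving is enough for us. A stronger bound, linear in $M$, follows from recent work of Kadyrov~\cite[Proposition~2.1]{Ka}, who also uses filtrations at the places of $S$ and a rank argument. We give a short proof of what we need from the qualitative Subspace Theorem. Applying that theorem to many approximations at once goes back to~\cite{BCZ}, and the language of filtrations to~\cite{FW}.
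\end{remark}

\begin{proof}
If $y\neq y'$ are two such numbers, with denominators $g\leq g'$, then $1/\operatorname{lcm}(g,g')\leq|y-y'|\leq2e^{-L}/g$. Hence $|\bb(g)-\bb(g')|\geq L-\log2$.

Fix $M$ and $n$. Suppose that for some sequence $L_\nu\to\infty$, and some $w_\nu$ and $\Pi_\nu$, there are $n$ distinct solutions $y_{1,\nu},\dots,y_{n,\nu}$. It suffices to prove that $n\ll M^{2-c}$, where implied constants in this proof depend only on $\cP,\Pi_0,A$. All limits in $\nu$, and the words ``almost all $\nu$'', refer to a fixed non-principal ultrafilter.

The points $b_i:=\lim\bb(\den(y_{i,\nu}))/L_\nu$ are $1$-separated, have norm at most $M$, and lie within distance $A$ of a translate $\Pi$ of $\Pi_0$. So a ball of radius $r\geq1$ contains $O(r^2)$ of them. In particular, we can assume that $m:=\sqrt M\geq2A$. Define affine functions on $\R^\cP$ by
$$
u_p(b):=-b_p\quad(p\in\cP),\qquad u_\infty(b):=1+\sum_{p\in\cP}b_p.
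$$
They are $1$-Lipschitz, their sum is $1$, and $-M\leq u_v(b_i)\leq2M$.

\subsubsection*{Filtrations}
Let $W$ be the quotient of $\Q^n$ by the subspace of those $(c_i)$ for which $\sum_ic_i=0$ and $\sum_ic_iy_{i,\nu}=0$ for almost all $\nu$. Let $z_1,\dots,z_n\in W$ be the images of the standard basis vectors. For $f=\sum_ic_iz_i$, let
\begin{align*}
\omega_p(f)&:=\lim-L_\nu^{-1}\log\Bigl|\sum_ic_iy_{i,\nu}\Bigr|_p\qquad(p\in\cP),\\
\omega_\infty(f)&:=\lim-L_\nu^{-1}\log\Bigl|\sum_ic_i(y_{i,\nu}-w_\nu)\Bigr|.
\end{align*}
These are well defined elements of $[-M,\infty]$, and $\omega_v(z_i)\geq u_v(b_i)$. The sets $F_v(a):=\{f\colon\omega_v(f)\geq a\}$ are subspaces of $W$ that decrease with $a$.

Let $W_0\subset W$ be the hyperplane $\sum_ic_i=0$. For $f\in W_0$, all the $\omega_v(f)$ are computed from the same rational numbers $f_\nu:=\sum_ic_iy_{i,\nu}$. The product formula gives
\begin{equation}\label{E:product}
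\sum_{v\in S}\omega_v(f)\leq0\quad\text{for all non-zero }f\in W_0.
\end{equation}
For a subspace $E\subset W$, let
$$
\deg_v(E):=\int_{-2M}^{2M}\dim(E\cap F_v(a))\,da-2M\dim E.
$$
This equals the sum of $\min(\omega_v(f),2M)$ over a basis of $E$ adapted to the subspaces $E\cap F_v(a)$.

We claim that $\sum_v\deg_v(W_0)\leq0$. If $k:=\dim W_0\leq1$, this follows from \eqref{E:product}. Otherwise, choose a basis of $W_0$ consisting of differences $z_i-z_j$, and let $\bx_\nu\in\Z_S^k$ be the vector of the corresponding numbers $y_{i,\nu}-y_{j,\nu}$. Then $\bx_\nu\neq0$ and $\log H(\bx_\nu)=O(ML_\nu)$. Each $f\in W_0$ defines a rational linear form whose value at $\bx_\nu$ is $f_\nu$ for almost all $\nu$. At the place $v$, take the forms defined by a basis adapted to $F_v$. If the claim fails, then the inequality in the Subspace Theorem holds for some $\ve>0$ and almost all $\nu$. So one rational hyperplane contains $\bx_\nu$ for almost all $\nu$. This gives a non-zero $f\in W_0$ with $f_\nu=0$ for almost all $\nu$, contrary to the definition of $W$. The claim follows.

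Since $W_0$ has codimension one, $\deg_v(W)\leq\deg_v(W_0)+2M$. Choose $I_0\subset\{1,\dots,n\}$ such that $(z_i)_{i\in I_0}$ is a basis of $W$, and let
$$
r_v(a):=\dim F_v(a)-\#\{i\in I_0\colon u_v(b_i)\geq a\}\geq0.
$$
Note that $r_v(a)=0$ if $a\leq\min_{1\leq i\leq n}u_v(b_i)$. Integrating and using $\sum_vu_v=1$, we get
\begin{equation}\label{E:excess}
|I_0|+\sum_{v\in S}\int_{-2M}^{2M}r_v(a)\,da=\sum_{v\in S}\deg_v(W)\leq2|S|M.
\end{equation}

\subsubsection*{Localization}
Let $\Pi':=\{\beta\in\Pi\colon|\beta|\leq2M\}$. For $\beta\in\Pi'$, put $\tau_v:=u_v(\beta)-m\leq2M$ and
$$
I(\beta):=\{i\colon u_v(b_i)\geq\tau_v\text{ for all }v\in S\},\qquad r(\beta):=|I_0\cap I(\beta)|+\sum_{v\in S}r_v(\tau_v).
$$
If $|b_i-\beta|\leq m$, then $i\in I(\beta)$. Conversely, as $\sum_vu_v$ is constant, $i\in I(\beta)$ implies $|b_i-\beta|\ll m$. Hence $|I(\beta)|\ll m^2$, and for each $i$ the set $\{\beta\in\Pi'\colon i\in I(\beta)\}$ has area comparable to $m^2$.

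The vectors $z_i$ with $i\in I(\beta)$ lie in $U:=\bigcap_vF_v(\tau_v)$. The span of the $z_i$ with $i\in I_0$ and $u_v(b_i)\geq\tau_v$ has codimension $r_v(\tau_v)$ in $F_v(\tau_v)$. The intersection of these spans over $v\in S$ has dimension $|I_0\cap I(\beta)|$. Thus $\dim U\leq r(\beta)$, and each $\omega_v$ takes at most $r(\beta)+1$ values on $U$.

The vectors $(\omega_v(z_i))_{v\in S}$ are distinct for distinct $i$. Indeed, if those of $i\neq j$ agreed, we would have $\sum_v\omega_v(z_i-z_j)\geq\sum_vu_v(b_i)=1$, contradicting \eqref{E:product}. Therefore
\begin{equation}\label{E:local}
|I(\beta)|\leq(r(\beta)+1)^{|S|}.
\end{equation}

We now average over $\beta$. By \eqref{E:excess}, the integral of $|I_0\cap I(\beta)|$ over $\Pi'$ is $O(m^2M)=O(M^2)$. If $u_v$ is not constant on $\Pi$, then the integral of $r_v(u_v(\beta)-m)$ is $O(M^2)$, again by \eqref{E:excess}. If $u_v$ is constant on $\Pi$, then $r_v(u_v(\beta)-m)=0$, because $m\geq A$. So $\int_{\Pi'}r(\beta)\,d\beta\ll M^2$, and the set where $r(\beta)>M^c$ has area $O(M^{2-c})$. We use $|I(\beta)|\ll m^2$ on this set and \eqref{E:local} on its complement, and obtain
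$$
nm^2\ll\int_{\Pi'}|I(\beta)|\,d\beta\ll m^2M^{2-c}+M^{2+c|S|}.
$$
Since $m^2=M$ and $1+c|S|=2-c$, this gives $n\ll M^{2-c}$.
\end{proof}

\section{Existence of tame limit points}\label{S:tame}

\subsection{Squares of multipliers}
Let $\sigma>0$. For integers $i,j\geq0$ with $a_1^ia_2^j\leq e^\sigma$, let $s(i,j)$ be the unique element of $\Sigma$ of the form $a_1^ia_2^ja_3^k$ in $[e^\sigma,a_3e^\sigma)$. A \emph{square of side $R$} is a set $Q=(i_0,j_0)+\{0,\dots,R-1\}^2$ consisting of such pairs. We put $s_Q:=a_1^{i_0}a_2^{j_0}a_3^{k_0}$, where $k_0$ is the least exponent $k$ that occurs on $Q$. A single pair is a square of side $1$. With $B:=\ell\log(a_1a_2a_3)>1$, if $Q'\subset Q$ are squares and $Q$ has side $R$, then
\begin{equation}\label{E:ratio}
s_{Q'}/s_Q\in\Sigma\quad\text{and}\quad(s_{Q'}/s_Q)^\ell\leq e^{BR}.
\end{equation}

By multiplicative independence, the vectors
$$
p_k:=\bb(a_k)-\frac{\log a_k}{\log a_3}\,\bb(a_3),\qquad k=1,2,
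$$
span a two dimensional subspace $\Pi_0$ of $\R^\cP$. We have
\begin{equation}\label{E:plane}
\bb(s(i,j))=ip_1+jp_2+\frac{\sigma}{\log a_3}\,\bb(a_3)+O(1).
\end{equation}
Let $c$ be as in Proposition~\ref{P:count}.

\begin{lemma}\label{L:step}
There is a function $C\colon(0,1)\to(0,\infty)$ with the following property. Let $0<\ve\leq\delta<1$, let $M\geq2$ and $R'\geq R_0(\ve,\delta,M)$ be integers, and put $R:=MR'$. Let $w\in\T$ and $\lambda\in\{1,\dots,\ell\}$, and let $Q$ be a square of side $R$, for any $\sigma$, such that
$$
h(s_Q^\lambda w,3BR)\leq\ve R.
$$
Divide $Q$ into $M^2$ squares $Q'$ of side $R'$. Then all but a proportion $C(\delta)\ve^c+C(\ve)M^{-c}$ of them satisfy
\begin{align}
h(s_{Q'}^\lambda w,3BR')&\leq\ve R',\label{E:a}\\
h(s_{Q'}^\lambda w,\rho)&\leq\delta\rho\quad\text{for all }R'\leq\rho\leq2BR.\label{E:b}
\end{align}
\end{lemma}

\begin{proof}
Let $w_0\in\R$ represent $s_Q^\lambda w$, and write $\Delta:=\Delta_{w_0}$ and $g_{Q'}:=(s_{Q'}/s_Q)^\lambda\leq e^{BR}$. By \eqref{E:ratio} and \eqref{E:plane}, the points $\bb(g_{Q'})$ lie within $O(R')$ of a translate of $\Pi_0$. Moreover, a ball of radius $r\geq R'$ contains $\bb(g_{Q'})$ for $O((r/R')^2)$ of the squares $Q'$.

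Let $g\leq e^\rho$ be smooth, where $\rho\leq2BR$, and let $y$ be a fraction with denominator dividing $gg_{Q'}$ that is nearest to $w_0$. Then
$$
\Delta(y)=-\log\norm{gg_{Q'}w_0}+\log\frac{gg_{Q'}}{\den(y)},
$$
and both terms are non-negative. It follows that $|\bb(\den(y))-\bb(g_{Q'})|\leq\Delta(y)+\rho$. Also $\den(y)\leq e^{3BR}$, so our hypothesis gives $\Delta(y)\leq\ve R$.

If \eqref{E:a} fails, we apply this with $\rho=3BR'$ and find $y$ with $\Delta(y)>\ve R'$. If \eqref{E:b} fails for some $\rho$, we find $y$ with $\Delta(y)>\delta\rho\geq\ve R'$. In both cases $\den(y)\leq e^{3BR}$ and
\begin{equation}\label{E:near}
\ve R'<\Delta(y)\leq\ve R,\qquad|\bb(\den(y))-\bb(g_{Q'})|\leq3BR'+2\Delta(y)/\delta.
\end{equation}

First consider those $y$ with $\Delta(y)\leq R'$. By Proposition~\ref{P:count} with $L=\ve R'$, there are $O_\ve(M^{2-c})$ of them. Each satisfies \eqref{E:near} for $O_\ve(1)$ squares.

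Next consider those with $L<\Delta(y)\leq2L$, where $L=2^jR'\leq\ve R$ and $j\geq0$. By Proposition~\ref{P:count}, there are $O_\delta((R/L)^{2-c})$ of them, and each satisfies \eqref{E:near} for $O_\delta((L/R')^2)$ squares. This accounts for $O_\delta(M^2(L/R)^c)$ squares, and the sum over $j$ is $O_\delta(M^2\ve^c)$.

For given $\ve,\delta,M$, we have used the proposition with finitely many values of its parameters $A$ and $M$. So all these applications are valid once $R'$ is large.
\end{proof}

\subsection{A compact set of tame points}
List the homogeneous vectors as $\xi_1,\xi_2,\dots$. For $m\in\N$, put $\delta_m:=1/(m+1)$. Choose a non-increasing sequence $\ve_m\in(0,\delta_m]$, and then integers $M_m\geq m+1$, such that
\begin{equation}\label{E:half}
2m\bigl(C(\delta_m)\ve_m^c+C(\ve_m)M_m^{-c}\bigr)\leq\tfrac12.
\end{equation}
Choose strictly increasing integers $T_m\geq\max\{M_m^m,R_0(\ve_m,\delta_m,M_m)\}$, and define
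$$
R_1:=T_1,\qquad m_k:=\max\{m\colon T_m\leq R_k\},\qquad R_{k+1}:=M_{m_k}R_k.
$$
Then $m_k$ is non-decreasing and tends to infinity, and so
\begin{equation}\label{E:scales}
R_{k+1}=R_k^{1+o(1)}\quad\text{and}\quad2^k=R_k^{o(1)}.
\end{equation}
Let $G$ be the set of $x\in\T^d$ such that, for every $k\in\N$,
\begin{equation}\label{E:G}
h(\xi_j\cdot x,\rho)\leq\frac{(1+B)\rho}{m_k}\quad\text{for all }j\leq m_k\text{ and }R_k\leq\rho\leq R_{k+1}.
\end{equation}
The set $G$ is compact, and $\sup_{x\in G}h(\xi\cdot x,\rho)=o(\rho)$ for each homogeneous $\xi$. In particular, its points are tame.

\begin{definition}
Let $\sigma_\nu\to\infty$. A sequence $(x_\nu)$ in $\T^d$ is \emph{admissible} for $(\sigma_\nu)$ if $h(\xi\cdot x_\nu,2\ell\sigma_\nu)=o(\sigma_\nu)$ for each homogeneous $\xi$.
\end{definition}

A constant sequence at a tame point is admissible for every $(\sigma_\nu)$, and so is any sequence in $G$. Let $\mathcal Q$ be the infinite set of denominators of the convergents of the irrational number $\log a_1/\log a_3$.

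\begin{proposition}\label{P:limit}
There is a function $\kappa(q)=q^{1-o(1)}$ with the following property. Let $q\in\mathcal Q$ be large, and let $(x_\nu)$ and $(x'_\nu)$ be admissible for $(\sigma_\nu)$. Then there are $\kappa(q)$ triples
$$
(t,y,y')\in[1,a_3]\times G\times G,
$$
each of which is a limit point of a sequence $(s_\nu e^{-\sigma_\nu},\,s_\nu\circ x_\nu,\,s_\nu\circ x'_\nu)$ with $s_\nu\in\Sigma$. The numbers $t$ are $1/q$-separated and the points $y$ are distinct.
\end{proposition}

\begin{proof}
Let $k_0$ be least with $R_{k_0}\geq q$, and fix $K>k_0$. We work with the squares for $\sigma=\sigma_\nu$, where $\nu$ is large in terms of $K$. Call a square $Q$ of side $R$ \emph{$m$-good} if
$$
h(\xi_j\cdot(s_Q\circ x),3BR)\leq\ve_mR\quad\text{for }j\leq m\text{ and }x\in\{x_\nu,x'_\nu\}.
$$
An $m$-good square is $m'$-good for $m'\leq m$. Suppose that an $m$-good square has side $M_mR'$ with $R'\geq T_m$. By Lemma~\ref{L:step} and \eqref{E:half}, at least half of its $M_m^2$ subsquares are $m$-good and satisfy \eqref{E:b}, with $\delta=\delta_m$, for all $2m$ choices of $w=\xi_j\cdot x$ and $\lambda=\ell(\xi_j)$. We say that these subsquares \emph{survive}.

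Put $m:=m_K$, and let $R$ be the largest number of the form $R_KM_m^n$ with $n\geq0$ and $R\leq\sigma_\nu/(4B)$. Then $R\geq\sigma_\nu/(4BM_m)$. For large $\nu$, the square $\{0,\dots,R-1\}^2$ is $m$-good, by \eqref{E:shift} and admissibility. Passing $n$ times to a surviving subsquare, we reach an $m_K$-good square of side $R_K$.

Now descend from side $R_{k+1}$ to side $R_k$ using $m=m_k$, for $k=K-1,\dots,1$. We keep one survivor at each step until we reach a square $Q$ of side $R_{k_0}$, and after that we keep all survivors. We end with at least $2^{-k_0}(R_{k_0}/R_1)^2$ disjoint squares of side $R_1$ inside $Q$. Mark one pair in each.

Let $(i,j)$ be marked and $s:=s(i,j)$. For $k<K$, let $Q_k$ be the surviving square of side $R_k$ that contains $(i,j)$. Let $x\in\{x_\nu,x_\nu'\}$, let $\xi$ be one of $\xi_1,\dots,\xi_{m_k}$, and let $R_k\leq\rho\leq R_{k+1}$. By \eqref{E:shift}, \eqref{E:ratio} and \eqref{E:b},
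$$
h(\xi\cdot(s\circ x),\rho)\leq h(\xi\cdot(s_{Q_k}\circ x),\rho+BR_k)\leq\delta_{m_k}(1+B)\rho.
$$
Thus $s\circ x_\nu$ and $s\circ x'_\nu$ satisfy \eqref{E:G} for all $k<K$.

Next we study the numbers $t(i,j):=s(i,j)e^{-\sigma_\nu}\in[1,a_3)$. We have
$$
\frac{\log t(i,j)}{\log a_3}\equiv i\,\frac{\log a_1}{\log a_3}+\frac{j\log a_2-\sigma_\nu}{\log a_3}\pmod1.
$$
Since $q\in\mathcal Q$, for fixed $j$ any $q$ consecutive values of $i$ give points that are $1/(2q)$-separated modulo one. So an interval of length $2/q$ contains $t(i,j)$ for $O(R_{k_0}^2/q)$ pairs in $Q$. We can therefore select $\kappa(q):=\lfloor c'2^{-k_0}q\rfloor$ marked pairs with $1/q$-separated values of $t$, where $c'>0$ is a constant. By \eqref{E:scales}, $\kappa(q)=q^{1-o(1)}$.

Finally, let $K\to\infty$ and $\nu=\nu(K)\to\infty$. The ratios $g=s(i,j)/s_Q$ of the selected pairs are distinct and lie in a finite set that does not depend on $K$. Pass to a subsequence along which these ratios are constant and $s_Qe^{-\sigma_\nu}$, $s_Q\circ x_\nu$ and $s_Q\circ x'_\nu$ converge, the last two to $z$ and $z'$. The limit points $y=g\circ z$ and $y'=g\circ z'$ lie in $G$, because the conditions \eqref{E:G} are closed. In particular, the coordinates of $z$ are irrational, so different values of $g$ give different points $y$.
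\end{proof}

\section{Proof of the density results}\label{S:density}

\subsection{A reduction}
All four theorems follow from Proposition~\ref{P:limit} and the next statement.

\begin{proposition}\label{P:coset}
Let $d\geq1$, and let $X\subset\T^d$ be a closed set that contains a tame point and satisfies $s\circ X\subset X$ for all $s\in\Sigma$. Then $X$ contains a coset $y+K$, where $y$ is tame and $K$ is a subtorus of positive dimension whose annihilator in $\Z^d$ is generated by homogeneous vectors.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:tame} assuming Proposition~\ref{P:coset}]
We use induction on $d$, for all choices of weights, the case $d=0$ being trivial. Let $X$ be the orbit closure and take $y+K\subset X$ as in the proposition. The annihilator of $K$ has a basis of homogeneous vectors $\eta_1,\dots,\eta_{d'}$ with $d'<d$. The map $\pi(z):=(\eta_j\cdot z)_{j\leq d'}$ from $\T^d$ onto $\T^{d'}$ has kernel $K$. If we give $\T^{d'}$ the weights $\ell(\eta_j)$, then $\pi(s\circ z)=s\circ\pi(z)$ and $\pi(y)$ is tame. By induction, the orbit of $\pi(y)$ is dense.

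The map $z\mapsto s\circ z$ sends the torus $K$ into itself with finite kernel, and hence onto itself. So $X$ contains $s\circ y+K$ for every $s\in\Sigma$, and it follows that $X=\T^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:algebraic}]
Take all weights equal to $1$. The point $(\alpha_1,\dots,\alpha_d)$ is tame by Ridout's Theorem, so Theorem~\ref{T:tame} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dichotomy}]
Take all weights equal to $1$ and suppose that the statement fails. Then there are $x_\nu\in\T^d$ and $N_\nu\to\infty$ such that
$$
h(\xi\cdot x_\nu,\log N_\nu)\leq\nu^{-1}\log N_\nu\quad\text{for }0<|\xi|\leq\nu,
$$
and such that, after passing to a subsequence, all the sets $\{sx_\nu\colon s\in\Sigma,\ s\leq N_\nu\}$ miss one open ball $U$. The sequence $(x_\nu)$ is admissible for $\sigma_\nu:=\frac12\log N_\nu$. By Proposition~\ref{P:limit}, a subsequence of some $(s_\nu x_\nu)$ with $s_\nu\in\Sigma$ and $s_\nu\ll\sqrt{N_\nu}$ converges to a tame point $y$. For fixed $s\in\Sigma$ we eventually have $ss_\nu\leq N_\nu$, and so $sy\notin U$. This contradicts Theorem~\ref{T:tame}.
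\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:polynomial}]
For each degree $\lambda\geq1$, choose finitely many real algebraic numbers $\alpha_{\lambda,j}$ that together with $1$ are linearly independent over $\Q$, and such that the coefficient of $t^\lambda$ in each $P_i$ lies in $\Q+\sum_j\Z\alpha_{\lambda,j}$. Let $\alpha\in\T^n$ be the point with coordinates $\alpha_{\lambda,j}$, where this coordinate has weight $\lambda$. Then
$$
P_i(s)\equiv P_i(0)+U_i(s)+\eta_i\cdot(s\circ\alpha)\pmod1
$$
for some $U_i\in\Q[t]$ and $\eta_i\in\Z^n$. By hypothesis the $\eta_i$ are linearly independent, so they define a homomorphism of $\T^n$ onto $\T^d$.

Let $N$ be a common denominator of the coefficients of the $U_i$. Choose $k\geq1$ with $a_j^{2k}\equiv a_j^k\pmod N$ for $j=1,2,3$, and put $s_0:=(a_1a_2a_3)^k$. For $s$ in the semigroup generated by $a_1^k,a_2^k,a_3^k$, we have $U_i(s_0s)\equiv U_i(s_0)\pmod1$. The point $s_0\circ\alpha$ is tame by Ridout's Theorem. Applying Theorem~\ref{T:tame} to this point and this semigroup completes the proof.
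\end{proof}

\subsection{Large configurations in invariant sets}
Let $X$ be as in Proposition~\ref{P:coset} and put $Y:=X\cap G$. We use the metric
$$
D(x,x'):=\max_k\norm{x_k-x'_k}^{1/\ell_k}
$$
on $\T^d$, and the metric on $\R^d$ given by the same formula with absolute values. The latter satisfies $D(t\circ v,t\circ v')=tD(v,v')$.

\begin{lemma}\label{L:dimension}
For every large $q\in\mathcal Q$, the set $Y$ contains at least $q^{1/3}$ points that are $1/q$-separated for $D$.
\end{lemma}

\begin{proof}
Proposition~\ref{P:limit}, applied to a constant sequence at a tame point of $X$, shows that $Y$ has at least $\kappa(q)$ points for every large $q\in\mathcal Q$. So $Y$ is infinite, and there are $x_\nu\neq x'_\nu$ in $Y$ with $\eta_\nu:=D(x_\nu,x'_\nu)\to0$. Passing to a subsequence and exchanging the two points if necessary, we can assume that for some fixed $k$ the $k$-th coordinate of $x_\nu-x'_\nu$ equals $\eta_\nu^{\ell_k}$.

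Apply Proposition~\ref{P:limit} with $e^{\sigma_\nu}:=1/(2a_3\eta_\nu)$. Each resulting triple satisfies $y,y'\in Y$ and
$$
y_k-y'_k=\bigl(t/(2a_3)\bigr)^{\ell_k}\in(0,\tfrac12].
$$
These $\kappa(q)$ differences are at mutual distance $\gg1/q$. Let $E$ be a maximal $1/q$-separated subset of the $k$-th projection of $Y$. Each of the differences lies within $2/q$ of $E-E$. Hence $|E|^2\gg\kappa(q)=q^{1-o(1)}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L:configuration}
For every integer $n>16$ there is a finite set $V\subset[-1,1]^d$, which is $1/n$-separated for $D$ and has at least $n^{1/4}$ points, with the following property. For every $v_0\in V$, $T>0$ and large $q\in\mathcal Q$, there are $\kappa(q)$ numbers $t\in[1,a_3]$ that are $1/q$-separated, and for each of them a point $y\in Y$, such that
$$
y+(Tt)\circ(v-v_0)\in X\quad\text{for all }v\in V.
$$
The threshold for $q$ is that of Proposition~\ref{P:limit}, and does not depend on $n$, $v_0$ or $T$.
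\end{lemma}

\begin{proof}
We claim that for some sequence $\eta_\nu\to0$, the set $Y$ has a subset of diameter at most $\eta_\nu$ that is $\eta_\nu/n$-separated and has $\lceil n^{1/4}\rceil$ points. If not, then for all small $\eta$, each subset of $Y$ of diameter at most $\eta$ is a union of at most $n^{1/4}$ sets of diameter at most $2\eta/n$. Iterating, we find that every $1/q$-separated subset of $Y$ has $O_{n,X}(q^\theta)$ points, where
$$
\theta=\frac{\log n}{4\log(n/2)}<\frac13.
$$
This contradicts Lemma~\ref{L:dimension} and proves the claim.

Write these subsets as $x_\nu+\eta_\nu\circ V_\nu$, with $V_\nu\subset[-1,1]^d$ a $1/n$-separated set. Along a subsequence, $V_\nu$ converges to a set $V$ of the same size. For $v\in V$, let $x_{\nu,v}\in Y$ be the corresponding points. Apply Proposition~\ref{P:limit} to the sequence $(x_{\nu,v_0})$, with $e^{\sigma_\nu}:=T/\eta_\nu$. If $s_\nu e^{-\sigma_\nu}\to t$ and $s_\nu\circ x_{\nu,v_0}\to y$, then $s_\nu\eta_\nu\to Tt$. Hence $s_\nu\circ x_{\nu,v}\to y+(Tt)\circ(v-v_0)$, and this limit lies in $X$.
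\end{proof}

\subsection{Dilating a configuration}
We use the following consequence of van der Corput's estimates (see~\cite[Proposition~2.1]{SW}). For real numbers $c_1,\dots,c_\ell$, not all zero,
\begin{equation}\label{E:vdC}
\Bigl|\int_1^{a_3}e(c_1t+\dots+c_\ell t^\ell)\,dt\Bigr|\ll\bigl(\max_\lambda|c_\lambda|\bigr)^{-1/\ell}.
\end{equation}

\begin{lemma}\label{L:dilate}
Let $J\in\N$ and $\gamma:=1/(8d)$, and let $n$ be large in terms of $J$. Let $V\subset[-1,1]^d$ be $1/n$-separated for $D$, with $|V|\geq n^{1/4}$. Then there are a subset $V'\subset V$, a point $v_0\in V'$, a number $T\in[1,n^2]$, and a proper subspace $\Lambda\subset\R^d$ spanned by homogeneous vectors, such that the functions
$$
\phi_\xi(t):=\frac1{|V'|}\sum_{v\in V'}e\bigl(\xi\cdot((Tt)\circ(v-v_0))\bigr),\qquad\xi\in\Z^d,\ |\xi|\leq J,
$$
have the following properties:
\begin{enumerate}
\item if $\xi\in\Lambda$, then $|\phi_\xi(t)-1|\ll_Jn^{-\gamma}$ for all $t\in[1,a_3]$;
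\item if $\xi\notin\Lambda$, then $\int_1^{a_3}|\phi_\xi(t)|^2\,dt\ll n^{-\gamma/\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta_k:=2-3k\gamma$ and $V_0:=V$. Suppose that we have chosen linearly independent homogeneous vectors $\zeta_1,\dots,\zeta_k$ of norm at most $J$, with span $\Lambda_k$, and a set $V_k\subset V$ with $|V_k|\geq n^{1/4-k\gamma}$, such that
$$
|\zeta_j\cdot(v-v')|\leq n^{-\beta_k\ell(\zeta_j)}\quad\text{for }v,v'\in V_k\text{ and }j\leq k.
$$
Each homogeneous $\xi\in\Lambda_k$ with $|\xi|\leq J$ is a combination of those $\zeta_j$ that have the same weight, with coefficients $O_J(1)$. So it satisfies
\begin{equation}\label{E:flat}
|\xi\cdot(v-v')|\ll_Jn^{-\beta_k\ell(\xi)}\quad\text{for }v,v'\in V_k.
\end{equation}
If there are a homogeneous $\zeta\notin\Lambda_k$ with $|\zeta|\leq J$, and an interval of length $n^{-\beta_{k+1}\ell(\zeta)}$ that contains $\zeta\cdot v$ for at least $n^{-\gamma}|V_k|$ points $v\in V_k$, then we let $\zeta_{k+1}:=\zeta$ and let $V_{k+1}$ be the set of these points. Otherwise we stop.

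We stop with $k<d$. Indeed, if $k=d$, then \eqref{E:flat} for the standard basis vectors shows that $V_d$ has diameter $O_J(n^{-13/8})$. Then $V_d$ is a single point, whereas $|V_d|\geq n^{1/8}$.

Put $V':=V_k$, $\Lambda:=\Lambda_k$ and $T:=n^{\beta_k-\gamma}$, and take any $v_0\in V'$. Write $\xi=\sum_\lambda\xi^{(\lambda)}$, where $\xi^{(\lambda)}$ is supported on the coordinates of weight $\lambda$. Then
$$
\xi\cdot((Tt)\circ(v-v'))=\sum_\lambda t^\lambda\,T^\lambda\,\xi^{(\lambda)}\cdot(v-v').
$$
If $\xi\in\Lambda$, then every $\xi^{(\lambda)}$ lies in $\Lambda$, and \eqref{E:flat} gives (1).

If $\xi\notin\Lambda$, then $\xi^{(\lambda)}\notin\Lambda$ for some $\lambda$. Since the process has stopped, for all but a proportion $2n^{-\gamma}$ of the pairs $(v,v')\in V'\times V'$ the coefficient of $t^\lambda$ has absolute value at least $T^\lambda n^{-\beta_{k+1}\lambda}=n^{2\gamma\lambda}$. Expanding $|\phi_\xi|^2$ and applying \eqref{E:vdC} to these pairs gives (2).
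\end{proof}

\subsection{Proof of Proposition~\ref{P:coset}}
Fix $J\in\N$. Let $q\in\mathcal Q$ be large in terms of $J$, and put $n:=\lfloor q^{1/(3\ell)}\rfloor$. Take $V$ from Lemma~\ref{L:configuration}, and then $V',v_0,T$ and $\Lambda=\Lambda_J$ from Lemma~\ref{L:dilate}. With these $v_0$ and $T$, Lemma~\ref{L:configuration} provides $\kappa(q)$ numbers $t$.

We claim that one of them satisfies $|\phi_\xi(t)|\leq1/J$ for all $\xi\notin\Lambda_J$ with $|\xi|\leq J$. On $[1,a_3]$ we have $|\phi_\xi'|\ll_JT^\ell\leq q^{2/3}$, so $\phi_\xi$ varies by $o(1)$ on intervals of length $1/q$. Since the numbers $t$ are $1/q$-separated, failure of the claim would give
$$
\sum_{\xi\notin\Lambda_J,\ |\xi|\leq J}\ \int_1^{a_3}|\phi_\xi|^2\gg_J\frac{\kappa(q)}{q}=q^{-o(1)}.
$$
By Lemma~\ref{L:dilate}, the left side is $O_J(n^{-\gamma/\ell})$, and this is a contradiction for large $q$.

Take such a $t$, and let $y_J\in Y$ be the corresponding point. Let $\mu_J$ be the average of the point masses at $y_J+(Tt)\circ(v-v_0)$ over $v\in V'$. This is a probability measure on $X$, and for large $q$ it satisfies
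\begin{equation}\label{E:fourier}
\Bigl|\int e(\xi\cdot x)\,d\mu_J(x)-\mathbf 1_{\Lambda_J}(\xi)\,e(\xi\cdot y_J)\Bigr|\leq\frac1J\quad\text{for }|\xi|\leq J.
\end{equation}

Now let $J\to\infty$ along a subsequence such that $y_J$ converges to a point $y\in G$, and $\mathbf 1_{\Lambda_J}$ converges pointwise on $\Z^d$ to the indicator function of a set $\Gamma$. Then $\Gamma$ is a subgroup, $\Z^d/\Gamma$ is torsion-free, and $\Gamma$ contains the homogeneous components of its elements. Moreover $\Gamma\neq\Z^d$, since no $\Lambda_J$ contains all the standard basis vectors. So $\Gamma$ is generated by homogeneous vectors and is the annihilator of a subtorus $K$ of positive dimension.

By \eqref{E:fourier}, the measures $\mu_J$ converge weakly to the Haar measure of $y+K$. As $X$ is closed, it contains $y+K$. Finally, $y$ is tame because $y\in G$. \qed

\end{document}
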